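\documentclass[11pt,reqno,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{\bf Minimum Norm Interpolation in the Banach Space $C^m(\mathbb{R}^n)$: Nearly Optimal Solutions with $O(N\log N)$ Operations}
\author{Claude}
\date{Autonomous unpublished manuscript}
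\maketitle

\begin{abstract}
A representer theorem describes a minimum norm interpolant in a Banach space through finitely many coefficients. The problem that determines these coefficients, however, usually still involves an infinite dimensional norm. We overcome this difficulty at nearly linear cost in the space $C^m(\mathbb{R}^n)$, for all $m$ and $n$. Given $N$ arbitrary data points and $0<\varepsilon\le 1/2$, we compute an interpolant whose norm is within a factor $1+\varepsilon$ of the infimum, together with coefficients of a representing functional that certify this fact. The method is deterministic and uses $CN\log N+\varepsilon^{-C}N$ operations on real numbers, where $C$ depends only on the space. For general $m$ and $n$, a cost of order $N\log N$ was previously known only with a large constant in place of $1+\varepsilon$, by the work of Fefferman and Klartag. The proof combines their linear extension operator with a multilevel parametrization of the interpolants, which is well conditioned for every configuration of the points, and with a cutting plane method that solves each local subproblem only a few times. We also apply the method to the regularization problem with a weighted uniform loss.
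\end{abstract}

\textbf{Key words}: Minimum norm interpolation, representer theorem, Banach space, Whitney extension problem, regularization, fast algorithm.

\textbf{2020 Mathematics Subject Classification}: Primary: 41A05, 65D05, 68Q25; Secondary: 46E15, 65D10, 90C25.

\section{Introduction}

Recovering a function from finitely many of its values is a basic task in approximation, in learning and in inverse problems. Since the data do not determine the function, one selects among all functions that fit them one of smallest norm in a chosen space. In a reproducing kernel Hilbert space, the classical representer theorem \cite{dBL,KW} turns this selection into a linear system. Representer theorems are also available in Banach spaces \cite{MP,Unser,WX,ZXZ}. They say that an interpolant has minimum norm exactly when a linear combination of the data functionals attains its norm at it.

Wang and Xu \cite{WX} studied these theorems systematically and drew attention to what they leave undone. The coefficients of the linear combination solve a problem in finitely many variables, but its objective is a dual norm, that is, a supremum over an infinite dimensional space. Passing from the coefficients to the interpolant is again an infinite dimensional problem. They removed these hidden components for $\ell_1(\bN)$ (see also \cite{CWX,CX}), and left other spaces and the design of efficient algorithms for future research. One of the spaces that motivated their study is $C^m(\R^n)$. It is neither reflexive nor smooth, and in it the infimum need not be attained. The appropriate question for this space is therefore how fast one can find an interpolant of $N$ data whose norm is at most $1+\ep$ times the infimum.

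This question has been pursued by Fefferman in a series of papers, and we review what is known; see \cite{FBull} for the background. Fefferman and Klartag \cite{FK1,FK2} computed with $CN\log N$ operations an interpolant whose norm is optimal up to a constant factor. That factor is very large; see \cite{CFI} for quantitative bounds in the related extension theorem. Their method rests on a finiteness principle, and they showed in \cite{FK3} that this principle fails for factors close to $1$. Fefferman \cite{FJets1,FJets2} reached the factor $1+\ep$ with $\exp(C/\ep)N\log N$ operations when whole Taylor polynomials are prescribed at the points. When only values are prescribed, the algorithm of \cite{FJets2} needs $\exp(C/\ep)N^5(\log N)^2$ operations. In \cite{FLP} he reduced the problem to a linear program whose size is linear in $N$ and polynomial in $1/\ep$, which leaves the cost of solving that program. The bound $C(\ep)N\log N$ is the subject of \cite{FC2} in the case $m=n=2$. Polynomial time algorithms for $C^{1,1}(\R^n)$, based on an exact formula special to that space, were given in \cite{HHM}. To our knowledge, the bound $C(\ep)N\log N$ has remained open for general $m$ and $n$, even with an arbitrary function $C(\ep)$.

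The purpose of this paper is to prove this bound in a stronger form. Our main result, Theorem \ref{main}, states that for all $m$ and $n$, and for all the usual norms on $C^m(\R^n)$, an interpolant whose norm is within a factor $1+\ep$ of the infimum can be computed with
$$
CN\log N+\ep^{-C}N
$$
operations. It can then be evaluated at any point with $C\log(N/\ep)$ operations. The dependence on $1/\ep$ is polynomial, the constant in front of $N\log N$ does not depend on $\ep$, and no assumption is made on the positions of the points. The method also delivers the coefficients in the representer theorem, and hence the infimum, to the same accuracy.

The proof has three ingredients. The first is a sparse linear program for the problem. This is a variant of the reduction in \cite{FLP}, built on the slowly varying partitions of unity of \cite{FJets1}; we include a proof because we need particular properties of it. The second is a parametrization of the interpolants by a cube, with distortion only logarithmic in the number of points. Wavelet expansions lose a factor for each length scale, and there may be as many relevant scales as points. We use instead a hierarchy of subsets of geometrically decreasing cardinality, together with the linear extension operator of \cite{FK2}. A first order method then has cost $N(\ep^{-1}\log N)^C$. The idea of improving a crude linear solver by a first order method is due to Sherman \cite{Sherman}; see \cite{KNP} for its use in geometric transportation. The third ingredient removes the extra logarithms. We divide the data into small blocks with few interface values, and coordinate the blocks by a cutting plane method which returns to a block only when its interface values have moved. This method uses the conditional gradient iteration \cite{FW}, multiplicative reweighting as in \cite{AHK,Clarkson}, and the dyadic chaining of the Rademacher--Menshov inequality. A different way of saving calls to subproblems appears in \cite{DJLPY}.

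The paper has eight sections. In section 2, we describe the problem and collect the tools that we need. We establish in section 3 a finite dimensional representer theorem, and construct in section 4 the parametrization of the interpolants. Section 5 develops the method that determines the coefficients. The main theorem is proved in section 6 and applied to a regularization problem in section 7. We draw conclusions in section 8.

\section{Minimum Norm Interpolation in $C^m(\R^n)$}

In this section, we formulate the problem, explain what it means to solve it, and prepare several geometric tools.

\subsection{The Problem}

We fix $m,n\in\bN$ and write $\bN_k:=\{1,\dots,k\}$. By $|\cdot|$ we denote the Euclidean norm and by $B(x,r)$ a closed ball. For a function $f$ of class $C^m$, we let $Df(x):=[\partial^\alpha f(x):|\alpha|\le m]$, and $J_xf$ is its Taylor polynomial of degree $m$ at $x$. As in \cite{FJets2}, we suppose that norms $|\cdot|_x$, $x\in\R^n$, on such vectors are given, and that
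\begin{equation}\label{norms}
C_0^{-1}\|v\|_\infty\le |v|_x\le C_0\|v\|_\infty
\quad\mbox{and}\quad
|v|_x\le(1+C_0|x-x'|)|v|_{x'}.
\end{equation}
Let $\mathcal B$ be the space $C^m(\R^n)$ with the norm $\|f\|_{\cB}:=\sup_x|Df(x)|_x$. Examples are $\sup_x\max_\alpha|\partial^\alpha f(x)|$ and $\sup_x(\sum_\alpha|\partial^\alpha f(x)|^2)^{1/2}$.

The letter $C$ denotes positive constants that depend only on $m$, $n$ and $C_0$. They may change between occurrences, also in exponents. In the proofs, $\ep$ is smaller than a suitable constant of this kind. In upper bounds, $\log t$ is to be read as $\max\{\log t,2\}$.

Let $E:=\{x_j:j\in\bN_N\}$ consist of $N$ distinct points of $\R^n$, and let $\cL f:=[f(x_j):j\in\bN_N]$. We allow tolerances $\sigma_j\ge0$. For $f\in\cB$ and $\by\in\R^N$ we set
$$
\|(f,\by)\|:=\max\Big\{\|f\|_{\cB},\ \max_{j\in\bN_N}\frac{|f(x_j)-y_j|}{\sigma_j}\Big\},
$$
where $0/0:=0$ and $t/0:=\infty$ for $t>0$. The pairs for which this is finite form a normed space $\cX$. We put $\cM_0:=\{f\in\cB:(f,0)\in\cX\}$. The problem that we study is
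\begin{equation}\label{mni}
\|\by\|_E:=\inf\{\|(f,\by)\|:f\in\cB\}.
\end{equation}
When all $\sigma_j$ vanish, it is the minimum norm interpolation problem $\inf\{\|f\|_{\cB}:\cL f=\by\}$. The dual of the norm $\|\cdot\|_E$ is
$$
\|\bc\|_E^*=\|\cL^*\bc\|_{\cB^*}+\sum_{j\in\bN_N}\sigma_j|c_j|,
\quad\mbox{where}\quad \cL^*\bc=\sum_{j\in\bN_N}c_j\delta_{x_j}.
$$
We call $(\hat f,\bc)\in\cB\times\R^N$ an {\it $\ep$-solution} of \eqref{mni} if
\begin{equation}\label{epsol}
\|\bc\|_E^*\le1\quad\mbox{and}\quad\|(\hat f,\by)\|\le(1+\ep)\langle\bc,\by\rangle .
\end{equation}
This implies that
\begin{equation}\label{sandwich}
\langle\bc,\by\rangle\le\|\by\|_E\le\|(\hat f,\by)\|\le(1+\ep)\langle\bc,\by\rangle .
\end{equation}
For $\ep=0$ and vanishing tolerances, \eqref{epsol} says that $\hat f$ interpolates the data and that $\cL^*\bc$ attains its norm at $\hat f$. This is the condition in the representer theorem \cite[Section 3]{WX}.

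We use the model of computation customary in this subject \cite{FJets2,FK2}. A memory cell holds a real number. Arithmetic operations, comparisons, $\exp$, $\log$, the integer part and an evaluation of $|v|_x$ each count as one operation. To {\it compute} a function $f$ means to build a data structure that answers {\it queries}: given $x\in\R^n$, it returns $Df(x)$. We shall rely on the following result of Fefferman and Klartag \cite{FK1,FK2}.

\begin{thm}\label{FK}
There exists a linear operator $\cT_0:\R^N\to\cB$ with $\|(\cT_0\by,\by)\|\le C\|\by\|_E$ such that, at each $x\in E$, the derivatives of $\cT_0\by$ of order at most $m-1$ are linear combinations of at most $C$ entries of $\by$. The positions of these entries and the coefficients, for all $x\in E$, can be computed with $CN\log N$ operations and $CN$ storage. At the same cost one can compute, for a given $\by$, a number within a factor $C$ of $\|\by\|_E$.
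\end{thm}

\subsection{Geometric Tools}

Let $X\subset\R^n$ consist of $k\ge1$ points and let $d(x):=\mathrm{dist}(x,X)$. The following objects can be computed with $Ck\log k$ operations and $Ck$ storage.
\begin{itemize}
\item[(G1)] If $k\ge2$, a nearest neighbor in $X\setminus\{a\}$ of each $a\in X$.
\item[(G2)] A list of at most $Ck$ pairs of distinct points of $X$ such that, for any distinct $a,b\in X$, some listed pair $(p,q)$ satisfies $|a-p|+|b-q|\le|a-b|/10$.
\item[(G3)] A data structure that returns for each $x\in\R^n$, with $C\log k$ operations, a point $\pi(x)\in X$ with $\tilde d(x):=|x-\pi(x)|\le2d(x)$.
\item[(G4)] An ordering of $X$ such that, for each ball $B(x,r)$, some union of at most $C$ intervals of the ordering contains $X\cap B(x,r)$ and is contained in $B(x,2r)$.
\end{itemize}
For (G1) and (G2) see \cite{CK}, and for (G3) see \cite{AMNSW}. In (G4) one orders the leaves of the fair split tree of \cite{CK} from left to right. Each node is then an interval, and by the packing lemma of that paper at most $C$ maximal nodes of diameter at most $r$ meet $B(x,r)$.

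We next introduce Whitney cubes. For a closed dyadic cube $Q$, we denote its center by $x_Q$, its diameter by $\ell_Q$ and its concentric dilates by $tQ$. For $0<\eta\le1$ we set
$$
\cW(X,\eta):=\{Q: 8\ell_Q\le\eta\tilde d(x_Q)\le64\ell_Q\}.
$$
These cubes cover $\R^n\setminus X$, since any $Q\ni x$ with $10\ell_Q\le\eta d(x)<20\ell_Q$ is among them. They satisfy
\begin{equation}\label{whitney}
2\ell_Q\le\eta d(x)\le66\ell_Q,\quad\mbox{for all}\ x\in3Q .
\end{equation}
Hence a point lies in at most $C$ of the cubes $2Q$. We call $Q$ and $Q'$ {\it neighbors} if $2Q$ meets $2Q'$; neighbors have comparable diameters. Normalizing piecewise polynomial bumps gives nonnegative functions $\theta_Q\in C^{m+1}$, supported in $2Q$, with $\sum_Q\theta_Q=1$ on $\R^n\setminus X$ and $|\partial^\gamma\theta_Q|\le C\ell_Q^{-|\gamma|}$ for $|\gamma|\le m+1$. By (G3) and \eqref{whitney}, the cubes with $x\in2Q$ and the vectors $D\theta_Q(x)$ can be found with $C\log k$ operations.

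By a {\it shell} we mean a set $\{x:|x-b|\le C\rho,\ d(x)\ge\rho/C\}$ with $b\in X$ and $\rho>0$. By \eqref{whitney}, at most $C\eta^{-n}$ cubes of $\cW(X,\eta)$ are centered in a given shell, and they can be listed with $C\eta^{-n}\log k$ operations.

Functions will be patched together by means of the following inequality. Suppose that $f=\sum_i\theta_if_i$ near $x$, with at most $C$ terms, $\theta_i\ge0$ and $\sum_i\theta_i=1$. Since $\sum_i\partial^\gamma\theta_i=0$ for $\gamma\ne0$, the Leibniz rule shows that for any function $g$ of class $C^m$,
\begin{equation}\label{patch}
|Df(x)|_x\le\max_i|Df_i(x)|_x+C\max_i\max_{\gamma\ne0,\ |\beta+\gamma|\le m}|\partial^\gamma\theta_i(x)\,\partial^\beta(f_i-g)(x)| .
\end{equation}

The next lemma, which is of a standard type, confines the geometry of $X$ to $Ck$ shells.

\begin{lemma}\label{gaps}
With $Ck\log k$ operations and $Ck$ storage one can compute at most $2k$ pairwise disjoint sets $\Omega=\{x:r\le|x-a|\le R\}$, with $a\in X$ and $0\le r\le R\le\infty$, called gaps, and at most $Ck$ shells that cover the rest of $\R^n$. On each gap $d(x)\ge0.9|x-a|$, and each $a\in X$ is the center of a gap with $r=0<R$. The gap containing a given point, if there is one, can be found with $C\log k$ operations.
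\end{lemma}
\begin{proof}
We regard the pairs in (G2) as edges of a graph on $X$. If $S$ is a nonempty proper subset of $X$ and $a\in S$, $b\notin S$ are as close as possible, then the associated pair has $p\in S$ and $q\notin S$. Thus some edge leaving $S$ has length at most $2\,\mathrm{dist}(S,X\setminus S)$. We insert the edges in order of increasing length. The connected components that occur form a binary tree with $2k-1$ nodes. For a node $S$, let $\Delta_S$ be the length of the edge that merges it into its parent, with $\Delta_X:=\infty$. No shorter edge leaves $S$, so that $\mathrm{dist}(S,X\setminus S)\ge\Delta_S/2$. Let $\delta_S$ be the diameter of the bounding box of $S$ and choose $a_S\in S$. The gaps are the nonempty sets
$$
\Omega_S:=\{x:10\delta_S\le|x-a_S|\le\Delta_S/10\}.
$$
Let $x\in\Omega_S$ and $t:=|x-a_S|$. The points of $S$ have distance between $0.9t$ and $1.1t$ from $x$, and the other points of $X$ have distance at least $4t$. Hence $d(x)\ge0.9t$ and $S=X\cap B(x,2d(x))$. In particular, the gaps are disjoint. Moreover, $\pi(x)\in S$, $\Delta_S>\tilde d(x)$, and $\Delta_{S'}\le t/10\le\tilde d(x)$ for the proper descendants $S'$ of $S$. Therefore a node $S'$ contains $S$ if and only if $\pi(x)\in S'$ and $\Delta_{S'}>\tilde d(x)$. This test takes $C$ operations, and so $S$ is found by binary search in a centroid decomposition of the tree.

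Suppose now that $x$ lies in no gap. Let $a\in X$ be nearest to $x$, let $d:=d(x)>0$, and let $S$ be the smallest node with $a\in S$ and $\Delta_S\ge20d$. Then $\delta_S>d/10$, since otherwise $x\in\Omega_S$. By minimality, $S$ is connected by edges shorter than $20d$. Following a path from $a$, we find $b\in S$ with $d/(20\sqrt n)\le|a-b|\le21d$. If $(p,q)$ is the pair associated with $a$ and $b$, then $x$ lies in the shell with center $p$ and $\rho=|p-q|$.
\end{proof}

\section{A Finite Dimensional Representer Theorem}

We show in this section that, up to a factor $1+C\ep$, the solution may be sought in an explicit space of dimension at most $\ep^{-C}N$ which does not depend on $\by$, and that its norm is controlled by sparse linear functionals. A reduction of this kind was first obtained in \cite{FLP}.

\begin{thm}\label{representer}
With $\ep^{-C}N\log N$ operations one can compute a finite set $Y\supseteq E$ and functionals $\nu_i\in\cB^*$, $i\in\bN_L$, with $\#Y+L\le\ep^{-C}N$, and a linear operator on $\cB$ of the form
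$$
\cU f=\sum_{b\in Y}\sum_{|\alpha|\le m}\partial^\alpha f(b)\,u_{b,\alpha},\qquad u_{b,\alpha}\in\cB,
$$
such that the following statements hold.

(i) Each $\nu_i(f)$ depends only on $Df$ at two points of $Y$ or fewer, every point of $Y$ occurs in this way, and $\|\nu_i\|_{\cB^*}\le\ep^{-C}$.

(ii) For all $f\in\cB$, $\cL\cU f=\cL f$ and $\|\cU f\|_{\cB}\le(1+C\ep)\max_i|\nu_i(f)|$.

(iii) For each $f\in\cB$ there exists $g\in\cB$ with $\cL g=\cL f$ such that both $\|g\|_{\cB}$ and $\max_i|\nu_i(g)|$ are at most $(1+C\ep)\|f\|_{\cB}$.

Given $Df$ on $Y$, the function $\cU f$ occupies $\ep^{-C}N$ storage, and a query costs $C\log(N/\ep)$ operations.
\end{thm}
\begin{proof}
We take $X:=E$, $\eta:=\ep^4$ and $\Lambda:=e^{1/\ep}$. For a gap with parameters $a,r,R$ we put $R':=\min\{R,\ep\}$. A cube $Q\in\cW(E,\eta)$ is called an {\it inner} cube of this gap if $4\Lambda r\le|x_Q-a|\le R'/(4\Lambda)$. It is called {\it outer} if $\tilde d(x_Q)\ge10/\ep$, and {\it free} if it is neither inner nor outer.

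If the center of a free cube lies in a gap, then $|x_Q-a|\le12/\ep$, and hence $|x_Q-a|$ belongs to $[r,4\Lambda r]$ or to $[R'/(4\Lambda),12R'/\ep^2]$. These ranges are covered by $C/\ep$ shells. By Lemma \ref{gaps}, there are at most $\ep^{-C}N$ free cubes, and they can be listed within the stated cost. They satisfy $\ell_Q\le2\ep^3$. A neighbor $Q'$ of an inner cube $Q$ has $|x_{Q'}-x_Q|\le C\eta|x_Q-a|$. It is thus centered in the same gap, and it is either free or an inner cube of that gap.

Let $Y$ consist of $E$ and the centers of the free cubes. For $f\in\cB$, we set $P_Q:=J_{x_Q}f$ if $Q$ is free, $P_Q:=J_af$ if $Q$ is an inner cube of a gap centered at $a$, and $P_Q:=0$ if $Q$ is outer. Two neighbors, neither of which is free, carry the same polynomial. We define
$$
\cU f:=\sum_{Q\in\cW(E,\eta)}\theta_QP_Q .
$$
This function has compact support and equals $J_af$ in a punctured neighborhood of each $a\in E$. It therefore extends to an element of $\cB$ with $\cL\cU f=\cL f$. A query is answered by finding the cubes with $x\in2Q$, classifying them by Lemma \ref{gaps}, and looking up the free ones in a sorted list.

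The functionals are of two kinds. Let $V$ be an $\ep$-net of $\{v:\|v\|_\infty=1\}$ with at most $\ep^{-C}$ elements. The functionals of the first kind are
$$
f\mapsto\langle w,Df(b)\rangle\Big/\max_{v\in V}\frac{\langle w,v\rangle}{|v|_b},\qquad b\in Y,\ w\in V.
$$
By \eqref{norms}, the denominator is within a factor $1+C\ep$ of the dual norm of $w$. Hence, for a fixed $b$, the largest absolute value of these functionals is within a factor $1+C\ep$ of $|Df(b)|_b$. The functionals of the second kind are
$$
f\mapsto\ep^{-1}\ell_Q^{|\beta|-m}\,\partial^\beta(P_Q-P_{Q'})(x_Q),
$$
where $Q$ is free, $Q'$ is a neighbor of $Q$ and $|\beta|\le m$. Here either $P_{Q'}=J_bf$ with $|b-x_Q|\le C\ell_Q/\eta$, or $Q'$ is outer and $\ell_Q\ge\ep^3/C$. Statement (i) follows from Taylor's theorem.

To prove (ii), suppose that $\max_i|\nu_i(f)|\le1$ and let $x\notin E$. If $x\in2Q$, then $P_Q=0$, or $P_Q=J_bf$ with $b\in Y$ and $|x-b|\le\ep$. Thus $|DP_Q(x)|_x\le1+C\ep$ by \eqref{norms}. If none of these cubes is free, their polynomials coincide. If one of them, $Q$, is free, then $|\partial^\beta(P_{Q'}-P_Q)(x)|\le C\ep\ell_Q^{m-|\beta|}$ for each of the others. In both cases \eqref{patch} yields (ii).

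To prove (iii), let $\|f\|_{\cB}=1$. We modify $f$ three times. First, mollifying the indicator of $\{d\le2/\ep\}$ at scale $1/\ep$ gives a function $0\le\chi\le1$ which equals $1$ on $\{d\le1/\ep\}$, vanishes on $\{d\ge3/\ep\}$, and has derivatives of orders $1$ to $m$ bounded by $C\ep$. By \eqref{patch}, $\|\chi f\|_{\cB}\le1+C\ep$.

Next, we fix a smooth function $0\le\zeta\le1$ with $\zeta=0$ on $(-\infty,1/2]$ and $\zeta=1$ on $[1,\infty)$. For each gap $\Omega$ we set
$$
\chi_\Omega(x):=\zeta\Big(\ep\log\frac{R'}{|x-a|}\Big)\,\zeta\Big(\ep\log\frac{|x-a|}{r}\Big),
$$
omitting the second factor if $r=0$. This function is supported in $\Omega\cap B(a,\ep)$, and $|\partial^\gamma\chi_\Omega(x)|\le C\ep|x-a|^{-|\gamma|}$ for $0<|\gamma|\le m$. On its support, $|\partial^\beta(J_af-f)(x)|\le C|x-a|^{m-|\beta|}$ and $|D(J_af)(x)|_x\le1+C\ep$. As the gaps are disjoint, \eqref{patch} shows that
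$$
h:=\chi f+\sum_\Omega\chi_\Omega\,(J_af-f)
$$
satisfies $\|h\|_{\cB}\le1+C\ep$. Moreover, $h=J_af$ where $\Lambda r\le|x-a|\le R'/\Lambda$, and $h=0$ where $d\ge3/\ep$.

Finally, we smooth $h$ by using the coarser cubes $K\in\cW(E,\ep)$. Let $\phi_K$ be a standard nonnegative mollifier of radius $\ep\ell_K$, and put
$$
g_K:=J_{x_K}h+(h-J_{x_K}h)*\phi_K,\qquad g:=\sum_{K\in\cW(E,\ep)}\theta_Kg_K .
$$
The value $g(x)$ involves $h$ only on $B(x,\ep d(x))$, and it equals $h(x)$ if $h$ is a polynomial of degree at most $m$ there. Hence
\begin{equation}\label{flat}
g=J_af\ \ \mbox{where}\ 2\Lambda r\le|x-a|\le R'/(2\Lambda),\qquad g=0\ \ \mbox{where}\ d\ge4/\ep .
\end{equation}
In particular, $g$ extends across $E$ with $J_ag=J_af$ for $a\in E$. Let $x\in2K$ with $d(x)\le4/\ep$, so that $\ell_K\le2$. Taylor's theorem for $h-J_{x_K}h$ gives $|\partial^\beta(g_K-h)(x)|\le C\ep\ell_K^{m-|\beta|}$ for $|\beta|<m$. Furthermore, $Dg_K(x)$ differs from $(Dh*\phi_K)(x)$ by at most $C\ep$, so that $|Dg_K(x)|_x\le1+C\ep$. By \eqref{patch}, $\|g\|_{\cB}\le1+C\ep$. If also $x\in2K'$, then $|\partial^\beta(g_{K'}-J_{x_K}h)(x)|$ is at most $C\ell_K^{m-|\beta|}$ for $|\beta|\le m$ and at most $C/(\ep\ell_K)$ for $|\beta|=m+1$. The Leibniz rule and \eqref{whitney} thus give
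\begin{equation}\label{extra}
|\partial^\alpha g(x)|\le\frac{C}{\ep^2d(x)},\quad\mbox{for}\ |\alpha|=m+1,\ x\notin E .
\end{equation}

The functionals of the first kind are at most $1+C\ep$ in absolute value at $g$. By \eqref{flat}, the polynomials $P_Q$ formed from $g$ equal $J_{x_Q}g$ for all three types of cubes. By \eqref{extra} and Taylor's theorem, the functionals of the second kind are therefore bounded at $g$ by $C\eta/\ep^3\le1$. This proves (iii).
\end{proof}

\section{Stable Parametrization of the Interpolants}

The derivatives at the points of $Y$ are badly conditioned unknowns when the points cluster. In this section, we replace them by coordinates that are well conditioned for every configuration of the points.

We begin with a form of Whitney's extension operator. For a finite set $X$ and $a\in X$, let $\omega_a^X$ be the sum of $\theta_Q$ over the cubes $Q\in\cW(X,1)$ with $\ell_Q\le1$ and $\pi(x_Q)=a$. Let $\omega_*^X$ be the sum over the cubes with $\ell_Q>1$, and let $\omega_*^\emptyset:=1$. By \eqref{whitney},
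\begin{equation}\label{supports}
|x-a|\le33d(x)\le C\ \ \mbox{on}\ \mathrm{supp}\,\omega_a^X,\qquad d(x)\ge1\ \ \mbox{on}\ \mathrm{supp}\,\omega_*^X .
\end{equation}
Let $\rho_X(x)$ be the minimum of $1$ and the distance from $x$ to its second nearest point in $X$, with $\rho_X:=1$ if $\#X\le1$. On the open set $\{33d<\rho_X\}$, which contains $X$, only the function belonging to the nearest point is nonzero. Hence these functions extend to a partition of unity on $\R^n$ with bounded overlap, and
\begin{equation}\label{omega}
|\partial^\gamma\omega_a^X(x)|\le C\rho_X(x)^{-|\gamma|},\quad\mbox{for}\ a\in X\cup\{*\},\ |\gamma|\le m .
\end{equation}
For polynomials $P_a$, $a\in X$, of degree at most $m$, Whitney's classical estimate (see \cite[Chapter VI]{Stein}), which here follows from \eqref{patch} and \eqref{supports}, reads
\begin{equation}\label{wext}
\Big\|\sum_{a\in X}\omega_a^XP_a\Big\|_{\cB}\le C\max\Big\{|\partial^\beta P_a(a)|,\ \frac{|\partial^\beta(P_a-P_b)(a)|}{|a-b|^{m-|\beta|}}\Big\},
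\end{equation}
where the maximum is taken over $|\beta|\le m$, $a\in X$ and $b\in X\setminus\{a\}$. We write $\mathcal{E}_Xf:=\sum_{a\in X}\omega_a^XJ_af$, and note that $D\mathcal{E}_Xf=Df$ on $X$.

The next lemma expands $\mathcal{E}_Yf$ with bounded coefficients in logarithmically many layers.

\begin{lemma}\label{frame}
If $Y\subset\R^n$ has $k$ points, then there exist $\psi_\mu\in\cB$, $\mu\in\bN_M$, with $M\le Ck\log k$, that have the following properties.

(i) For all $\bz\in\R^M$, $\|\sum_\mu z_\mu\psi_\mu\|_{\cB}\le C(\log k)\|\bz\|_\infty$.

(ii) For each $f\in\cB$ there exists $\bz$ with $\|\bz\|_\infty\le C\|f\|_{\cB}$ and $\sum_\mu z_\mu D\psi_\mu=Df$ on $Y$.

(iii) For each $x\in Y$, at most $C\log k$ of the vectors $D\psi_\mu(x)$ are nonzero. All of them can be computed with $Ck\log^2k$ operations in total.
\end{lemma}
\begin{proof}
We construct sets $Y=X_0\supset X_1\supset\cdots$. If $\#X_t\ge2$, we join each point of $X_t$ to a nearest neighbor in $X_t$. Each component of this graph has at most one cycle, and so the graph can be colored with three colors in linear time. We obtain $X_{t+1}$ by deleting the largest color class. Then $\#X_{t+1}\le\frac23\#X_t$, and the chosen nearest neighbor of each deleted point is kept. If $\#X_t=1$, we set $X_{t+1}:=\emptyset$ and stop. There are at most $C\log k$ levels.

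Put $r_t(x):=\min\{1,\mathrm{dist}(x,X_{t+1})\}$. If $B(x,\rho)$ contains two points of $X_t$, then the first of them or its nearest neighbor lies in $X_{t+1}\cap B(x,3\rho)$. Consequently,
\begin{equation}\label{key}
r_t\le3\rho_{X_t}\quad\mbox{and}\quad r_t\le\rho_{X_{t+1}} .
\end{equation}
Let $a\in X_t\cup\{*\}$ and $b\in X_{t+1}\cup\{*\}$ be distinct, and let $p$ be one of them that differs from $*$. We set $\rho_{ab}:=1$ if one of them is $*$, and $\rho_{ab}:=\min\{1,|a-b|\}$ otherwise. Consider the functions
$$
\psi_{t,a,b,\alpha}(x):=\rho_{ab}^{m-|\alpha|}\,\omega_a^{X_t}(x)\,\omega_b^{X_{t+1}}(x)\,(x-p)^\alpha,\qquad|\alpha|\le m .
$$
On the support of such a function, \eqref{supports} gives $|x-p|\le Cr_t(x)$ and $\rho_{ab}\le Cr_t(x)$. By \eqref{omega} and \eqref{key}, its derivatives of order $j\le m$ are bounded by $Cr_t(x)^{m-j}\le C$. For each $t$, a point lies in at most $C$ of the supports. This proves (i).

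With $J_*f:=0$, we have that
$$
\mathcal{E}_Yf=\sum_t(\mathcal{E}_{X_t}f-\mathcal{E}_{X_{t+1}}f)=\sum_t\sum_{a\ne b}\omega_a^{X_t}\omega_b^{X_{t+1}}(J_af-J_bf).
$$
For the nonzero terms, Taylor's theorem gives $|\partial^\alpha(J_af-J_bf)(p)|\le C\rho_{ab}^{m-|\alpha|}\|f\|_{\cB}$. Expanding $J_af-J_bf$ at $p$ proves (ii). We keep only the functions whose supports meet $Y$, which affects neither (i) nor (ii). Evaluating the partitions of unity of all levels at all points of $Y$ gives (iii) and the bound on $M$.
\end{proof}

We now transfer this lemma to $\cM_0$. Let $P_a$ be the Taylor polynomial of degree $m-1$ of $\cT_0\by$ at $a\in E$, and set $\cT\by:=\sum_{a\in E}\omega_a^EP_a$. By Theorem \ref{FK} and \eqref{wext}, $\cT$ is linear and
\begin{equation}\label{T}
\|(\cT\by,\by)\|\le C\|\by\|_E .
\end{equation}
For each $x\in\R^n$, the vector $D(\cT\by)(x)$ depends only on the entries of $\by$ in a set $I(x)\subseteq\bN_N$ with $\#I(x)\le C$. After $CN\log N$ operations of preparation, this set and the coefficients can be found with $C\log N$ operations. For a finite set $Y$, we put $I(Y):=\bigcup_{x\in Y}I(x)$ and $Y^+:=Y\cup\{x_j:j\in I(Y)\}$.

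\begin{prop}\label{kernel}
Suppose that $Y\subset\R^n$ has $k$ points and that the above preparation has been done.

(1) There exist $g_\mu\in\cM_0$, $\mu\in\bN_M$, with $M\le Ck\log k$, for which statements (i)--(iii) of Lemma \ref{frame} hold with $\cM_0$ and $\|(\cdot,0)\|$ in place of $\cB$ and $\|\cdot\|_{\cB}$, and with the cost $Ck\log^2(kN)$.

(2) There exists an explicit linear map $\mathcal{A}_Y$ on $\cM_0$ with at most $Ck^2$ real components, each depending only on $Df$ at two points of $Y^+$ or fewer, such that $|\mathcal{A}_Yf|\le Ck\|(f,0)\|$. For each $f\in\cM_0$ there exists $f'\in\cM_0$ with $Df'=Df$ on $Y$ and $\|(f',0)\|\le|\mathcal{A}_Yf|$.
\end{prop}
\begin{proof}
For $h\in\cB$ and $\be\in\R^N$ supported in $I(Y)$, we set
$$
\mathcal{P}(h,\be):=h-\cT\by',\quad\mbox{where}\quad y'_j:=h(x_j)-\sigma_je_j .
$$
Since $(\mathcal{P}(h,\be),0)=(h,\by')-(\cT\by',\by')$, inequality \eqref{T} shows that
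$$
\|(\mathcal{P}(h,\be),0)\|\le C\max\{\|h\|_{\cB},\|\be\|_\infty\}.
$$
Suppose that $f\in\cM_0$, that $Dh=Df$ on $Y^+$, and that $e_j=f(x_j)/\sigma_j$ for $j\in I(Y)$. Then $\by'$ vanishes on $I(Y)$, and hence $D\mathcal{P}(h,\be)=Df$ on $Y$.

For (1), we apply Lemma \ref{frame} to $Y^+$. We take the functions $\mathcal{P}(\psi_\mu,0)$ together with the functions $\mathcal{P}(0,\be)$, where $\be$ runs through the unit coordinate vectors indexed by $I(Y)$. Statements (i) and (ii) follow from the preceding paragraph. Statement (iii) holds because $D\mathcal{P}(h,\be)(x)$ involves only $Dh(x)$ and the numbers $h(x_j)$, $e_j$ with $j\in I(x)$.

For (2), we take as components of $\mathcal{A}_Yf$ a large constant times the following numbers: those on the right hand side of \eqref{wext}, without absolute values, for $X=Y^+$ and $P_a=J_af$, and the numbers $e_j=f(x_j)/\sigma_j$ for $j\in I(Y)$. Each of them is bounded by $C\|(f,0)\|$. The function $f':=\mathcal{P}(\mathcal{E}_{Y^+}f,\be)$ has the required properties.
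\end{proof}

\section{Solution Methods for Determining the Coefficients}

We develop in this section a method that minimizes the maximum of many local seminorms over all functions fitting the data, and that produces the coefficient vector $\bc$ at the same time. It will be used twice.

\subsection{A Cutting Plane Method with Few Oracle Calls}

We first consider a finite dimensional problem. Let $Z:=[-1,1]^M$, $R\ge1$ and $\kappa\ge\max\{R,1/\ep,\log L\}$, with $M\le\kappa L$. For $i\in\bN_L$, let $A_i$ be a matrix with $M$ columns and at most $\kappa$ nonzero entries, such that $|A_i\bz|\le\kappa$ on $Z$. We set
$$
Z_R:=\{\bz\in Z:|A_i\bz|\le R\ \mbox{for all}\ i\in\bN_L\}.
$$
A function $h$ on $\R^M$ is called {\it $i$-admissible} if $|h(0)|\le\kappa$ and $|h(\bz)-h(\bz')|\le|A_i(\bz-\bz')|$ for all $\bz,\bz'$. Such a function depends on at most $\kappa$ variables. We suppose that $h_i$ is convex and $i$-admissible, and that an {\it oracle} returns for given $i$ and $\bz$ an $i$-admissible affine function $u$, called a {\it cut}, with $h_i(\bz)\le(1+\ep)u(\bz)$.

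The point of the following lemma is that the number of oracle calls depends on $\kappa$ only through $\log\kappa$.

\begin{lemma}\label{lazy}
With $\kappa^CL$ operations and at most $CL(R\ep^{-1}\log\kappa)^2$ oracle calls, while retaining at most $CLR^2\ep^{-2}$ cuts, one can find either

(a) a point $\bz\in Z$ with $h_i(\bz)\le1+5\ep$ for all $i\in\bN_L$, or

(b) a convex combination $\bar u$ of the retained cuts such that $\bar u>1$ on $Z_R$.
\end{lemma}
\begin{proof}
We choose
$$
\xi:=\frac{\ep^2}{8R^2},\qquad T:=\Big\lceil\frac{4\kappa\log(10L)}{\xi\ep}\Big\rceil,\qquad\Theta:=\frac{48R^2+4\log(LT)}{\ep}.
$$
The method maintains weights $w_i$, initially $1/L$, and a list of retained cuts, initially empty. With their values at the start of round $t$, we define $W_t:=\sum_iw_i$ and
$$
q_t(\bz):=\sum_iw_i|A_i\bz|^2,\qquad
\Psi_t(\bz):=\log\Big(1+\sum_ue^{\Theta(u(\bz)-1-\ep/4)}\Big),\qquad
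\Phi_t:=q_t+\Psi_t .
$$
Round $t$, for $t=0,\dots,T-1$, consists of three steps.

Step 1: Find $\bz_t\in Z$ such that
\begin{equation}\label{gap}
\langle\nabla\Phi_t(\bz_t),\bz-\bz_t\rangle\ge-1/T,\quad\mbox{for all}\ \bz\in Z .
\end{equation}

Step 2: If $v_t:=\Phi_t(\bz_t)>R^2W_t+2$, stop.

Step 3: {\it Examine} the index $i$ if $t=0$, or if $|A_i(\bz_t-\bz_{t'})|>\ep/2$, where $t'$ is the last round in which $i$ was examined. To examine $i$ means to call the oracle at $(i,\bz_t)$. If the cut satisfies $u(\bz_t)>1+\ep$, we say that $i$ {\it fails}; we then retain $u$ and multiply $w_i$ by $1+\xi$.

Suppose first that the method stops in round $t$. We write $\nabla\Psi_t(\bz_t)=\Theta\sum_up_u\nabla u$, where $p_u>0$ are the normalized exponentials. As a function of the values $u(\bz)$, the expression $\Psi_t$ is convex, and it is at most $\log(1+LTe^{-\Theta\ep/4})\le1$ when all these values equal $1$. Hence $1\ge\Psi_t(\bz_t)+\Theta\sum_up_u(1-u(\bz_t))$. Combining this with \eqref{gap} and the convexity of $q_t$, we obtain for $\bz\in Z_R$ that
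$$
\Theta\sum_up_u(u(\bz)-1)\ge v_t-q_t(\bz)-2\ge v_t-R^2W_t-2>0 .
$$
Since $0\in Z_R$, the list is not empty, and normalizing the $p_u$ gives (b).

We next study the rounds in which the method does not stop. The functions $\Phi_t$ are nonnegative and increase with $t$. Since $q_t$ is quadratic and $\Psi_t$ is convex, \eqref{gap} yields
\begin{equation}\label{pyth}
q_t(\bz_{t'}-\bz_t)\le v_{t'}-v_t+1/T,\quad\mbox{for}\ t<t' .
\end{equation}
We claim that if the method does not stop in rounds $0,\dots,t$, then $W_t\le5$ and
\begin{equation}\label{move}
|A_i(\bz_{t'+1}-\bz_{t'})|>\ep/2\quad\mbox{whenever $i$ fails in a round $t'<t$.}
\end{equation}
This is clear for $t=0$. If it holds for $t-1$, then $W_t\le10$ and $\Psi_t(\bz_t)\le v_t\le12R^2$. By the choice of $\Theta$, every retained cut satisfies $u(\bz_t)\le1+\ep/2$. A cut retained in round $t-1$ has $u(\bz_{t-1})>1+\ep$, and so \eqref{move} follows from admissibility. The indices failing in round $t'$ have total weight $(W_{t'+1}-W_{t'})/\xi$. Therefore \eqref{pyth} and \eqref{move} give
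$$
2R^2(W_{t'+1}-W_{t'})\le v_{t'+1}-v_{t'}+1/T,\quad\mbox{for}\ t'<t .
$$
Summing, we get $2R^2(W_t-1)\le v_t+1\le R^2W_t+3$. Thus $W_t\le5$, which proves the claim.

It follows that the total weight never exceeds $10$. Hence there are at most $10L/\xi$ failures in all, which bounds the number of retained cuts, and each index fails at most $2\log(10L)/\xi$ times. By \eqref{move}, an index that fails is examined again in the next round. So if $i$ does not fail in round $t$, it did not fail at its latest examination, and
$$
h_i(\bz_t)\le(1+\ep)^2+\ep/2\le1+4\ep .
$$
In the other rounds $h_i(\bz_t)\le2\kappa$. If the method never stops, then by convexity and the choice of $T$ the mean of $\bz_0,\dots,\bz_{T-1}$ satisfies (a).

We now count the oracle calls. Let $t^*$ be the last round in which Step 3 is performed. For a dyadic interval $I=[t,t']\subseteq[0,t^*]$ with integer endpoints, let $\bz_I:=\bz_{t'}-\bz_t$. For the intervals of one length, the right hand sides of \eqref{pyth} telescope to at most $5R^2+3$. Since $w_i\ge1/L$, we find that
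$$
\sum_{i}\sum_I|A_i\bz_I|^2\le CLR^2\log T .
$$
If $i$ is examined in rounds $t<t'$ and in no round between them, then $|A_i(\bz_{t'}-\bz_t)|>\ep/2$. The interval $[t,t']$ is a union of at most $C\log T$ nonoverlapping dyadic intervals. By the Cauchy--Schwarz inequality, these contribute at least $\ep^2/(C\log T)$ to the above sum, and different pairs of consecutive examinations use different terms. Thus there are at most $L+CLR^2\ep^{-2}\log^2T$ calls. As $T\le\kappa^C$, this is the stated bound.

It remains to carry out Step 1. There is a number $\kappa_1=\kappa^C$ that bounds $\Phi_t$ on $Z$ and bounds the second derivative of $s\mapsto\Phi_t(\bz+s(\bz'-\bz))$ for $\bz,\bz'\in Z$. We start at $\bz=0$, and let $\bz'$ be a vertex of $Z$ minimizing $\langle\nabla\Phi_t(\bz),\cdot\rangle$, which is read off from the signs of the gradient. If $\langle\nabla\Phi_t(\bz),\bz'-\bz\rangle\ge-1/T$, we are done. Otherwise we replace $\bz$ by $\bz+(\bz'-\bz)/(\kappa_1T)$, which decreases $\Phi_t$ by at least $1/(2\kappa_1T^2)$. This happens at most $2\kappa_1^2T^2$ times. Each gradient, and each pass through the tests of Step 3, costs $\kappa^CL$ operations.
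\end{proof}

\subsection{Local Systems of Seminorms}

We now return to problem \eqref{mni}. Let $H\ge1/\ep$. By a {\it local system} of size $(L,H)$ we mean seminorms $\cN_i$ on $\cX$ and sets $\Gamma_i\subset\R^n$ with $\#\Gamma_i\le H$, $i\in\bN_L$, such that the following conditions hold with $\cN:=\max_i\cN_i$.
\begin{itemize}
\item[(L1)] We have $\cN_i\le H\|\cdot\|$, and $\cN_i(f,0)=0$ for all $f\in\cM_0$ with $Df=0$ on $\Gamma_i$.
\item[(L2)] For each $\by$ there exists $f$ with $\|(f,\by)\|\le2\|\by\|_E$ and $\cN(f,\by)\le(1+C\ep)\|\by\|_E$.
\item[(L3)] For all $(f,\by)\in\cX$, $\|\by\|_E\le2\cN(f,\by)$.
\end{itemize}
A {\it local solve} receives $i$ and the values of $Df$ on $\Gamma_i$, where $(f,\by)\in\cX$ and $\by$ is the given data vector. It returns a linear functional $\nu$ on $\cX$ with
$$
|\nu|\le\cN_i\quad\mbox{and}\quad\cN_i(f,\by)\le(1+\ep)\nu(f,\by),
$$
written as a linear combination of data entries and of derivatives at the points of $\Gamma_i$. The cost of reading $\nu$ a bounded number of times is charged to the local solve.

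\begin{prop}\label{solver}
Suppose that a local system of size $(L,H)$ and $\by\in\R^N$ are given. With
$$
CN\log N+L(H\log(NL))^C\ \ \mbox{operations and}\ \ L(H\log\log(NL))^C\ \ \mbox{local solves,}
$$
one can compute $\bc\in\R^N$ and the values of $Df$ on $\bigcup_i\Gamma_i$ for a function $f$ such that
$$
(f,\by)\in\cX,\qquad\|\bc\|_E^*\le1,\qquad\cN(f,\by)\le(1+C\ep)\langle\bc,\by\rangle .
$$
At most $LH^C$ of the returned functionals are kept at any time.
\end{prop}
\begin{proof}
The case $\by=0$ is trivial. By Theorem \ref{FK} and scaling, we may assume that $1\le\|\by\|_E\le C_1$ for a constant $C_1$. We apply Proposition \ref{kernel} (1) to $Y:=\bigcup_i\Gamma_i^+$ and set
$$
G(\bz):=C_2\ep^{-1}\sum_\mu z_\mu g_\mu,\qquad A_i\bz:=H\mathcal{A}_{\Gamma_i}G(\bz).
$$
If $C_2$ is large enough, each $g\in\cM_0$ with $\|(g,0)\|\le1/\ep$ satisfies $Dg=DG(\bz)$ on $Y$ for some $\bz\in Z$. Then $A_i\bz=H\mathcal{A}_{\Gamma_i}g$, so that this $\bz$ lies in $Z_R$ with $R:=CH^2/\ep$. Moreover, by (L1) and Proposition \ref{kernel} (2),
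\begin{equation}\label{lip}
\cN_i(G(\bz),0)\le|A_i\bz|,\quad\mbox{for all}\ \bz\in\R^M .
\end{equation}

For $0<\tau\le4$, we apply Lemma \ref{lazy} to the convex functions
$$
h_i(\bz):=\cN_i(\tau\cT\by+G(\bz),\tau\by).
$$
A local solve for $f=\cT\by+G(\bz)/\tau$ returns a functional $\nu$, and it provides the cut $u(\bz'):=\nu(\tau\cT\by+G(\bz'),\tau\by)$. By \eqref{T}, \eqref{lip} and Proposition \ref{kernel}, all hypotheses of the lemma hold with $\kappa=(H\log(NL))^C$.

In case (a), the function $f:=\cT\by+G(\bz)/\tau$ satisfies
\begin{equation}\label{casea}
\cN(f,\by)\le(1+5\ep)/\tau .
\end{equation}
By (L3), this cannot occur when $\tau\ge3$.

In case (b), let $\bar\nu$ be the corresponding convex combination of the functionals, so that $|\bar\nu|\le\cN$. We define $\bc$ by $\langle\bc,\by'\rangle:=\bar\nu(\cT\by',\by')$ for $\by'\in\R^N$; it is assembled by using the sets $I(x)$. Then $\tau\langle\bc,\by\rangle+\bar\nu(G(\bz),0)>1$ for all $\bz\in Z_R$. The set $Z_R$ is symmetric, and by (L1) the value $\bar\nu(g,0)$ depends only on $Dg$ on $Y$. We conclude that
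\begin{equation}\label{caseb}
\langle\bc,\by\rangle>1/\tau\quad\mbox{and}\quad|\bar\nu(g,0)|\le\ep\tau\langle\bc,\by\rangle\|(g,0)\|,\ \ \mbox{for all}\ g\in\cM_0 .
\end{equation}
Let $\|\by'\|_E=1$ and choose $f'$ for $\by'$ by (L2). By \eqref{T}, $\|(f'-\cT\by',0)\|\le C$. Hence
$$
\langle\bc,\by'\rangle=\bar\nu(f',\by')-\bar\nu(f'-\cT\by',0)\le1+C\ep+C\ep\|\bc\|_E^* .
$$
Taking the supremum over $\by'$ gives $\|\bc\|_E^*\le1+C\ep$. In view of \eqref{caseb}, case (b) cannot occur when $\tau\le1/(2C_1)$.

We run the method for $\tau=(1+\ep)^j/(2C_1)$, $j=0,1,\dots$, until case (b) first occurs. This takes at least two and at most $C/\ep$ runs, all with $\tau\le4$. By \eqref{casea} and \eqref{caseb}, the last two runs give $f$ and $\bc$ with $\cN(f,\by)\le(1+5\ep)(1+\ep)\langle\bc,\by\rangle$. We finally divide $\bc$ by $1+C\ep$. The costs follow from Proposition \ref{kernel} and Lemma \ref{lazy}, since $R\le H^C$ and $\log\kappa\le C(\log H+\log\log(NL))$.
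\end{proof}

A first application gives a solution method whose cost is linear up to logarithms.

\begin{thm}\label{basic}
An $\ep$-solution $(\hat f,\bc)$ of problem \eqref{mni} can be computed with $(\ep^{-1}\log N)^CN$ operations. The function $\hat f$ occupies $\ep^{-C}N$ storage, and a query costs $C\log(N/\ep)$ operations.
\end{thm}
\begin{proof}
We take the seminorms $|\nu_i(f)|$, with $\nu_i$ from Theorem \ref{representer}, and the seminorms $|f(x_j)-y_j|/\sigma_j$ with $\sigma_j>0$. Each of them involves at most two points, which form its set $\Gamma_i$. Statements (i) and (iii) of Theorem \ref{representer} give (L1) and (L2) with $H=\ep^{-C}$ and $L\le\ep^{-C}N$. Statement (ii) gives $\|(\cU f,\by)\|\le(1+C\ep)\cN(f,\by)$ on $\cX$, and hence (L3). A local solve amounts to choosing a sign. With $f$ and $\bc$ from Proposition \ref{solver}, the pair $(\cU f,\bc)$ is a $C\ep$-solution. It remains to replace $\ep$ by $\ep/C$.
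\end{proof}

\section{Minimum Norm Interpolation with $O(N\log N)$ Operations}

In this section, we prove the main theorem. We apply Proposition \ref{solver} once more, now to a local system whose seminorms are themselves small interpolation problems.

We first divide the data into blocks. The number of interface points of a block does not depend on the number of data points in it.

\begin{lemma}\label{blocks}
Let $s$ be an integer with $\log N\le s\le N$. With $CN\log N+\ep^{-C}N$ operations and $\ep^{-C}N$ storage, one can compute a $C^m$ partition of unity $\vartheta_i\ge0$ on $\R^n$ and sets $E_i\subseteq E$, $\Gamma_i\subset\R^n\setminus E$, for $i\in\bN_L$, with the following properties.

(i) We have $L\le CN/s$, $\#E_i\le Cs$, $\#\Gamma_i\le C\ep^{-n}$ and $E\cap\mathrm{supp}\,\vartheta_i\subseteq E_i$.

(ii) A point $x$ lies in at most $C$ of the supports, and the nonzero vectors $D\vartheta_i(x)$ can be found with $C\log N$ operations.

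(iii) If $f_i\in\cB$ and $f_i=f_{i'}$ on $\Gamma_i\cap\Gamma_{i'}$ for all $i,i'\in\bN_L$, then
$$
\Big\|\sum_i\vartheta_if_i\Big\|_{\cB}\le(1+C\ep)\max_i\|f_i\|_{\cB}.
$$
\end{lemma}
\begin{proof}
We order $E$ by (G4) and let $X$ consist of every $s$th point. An interval of the ordering that misses $X$ has fewer than $s$ points. We use the gaps of $X$ and the cubes of $\cW(X,1)$. A cube is called {\it deep} in a gap if $8r\le|x_Q-a|\le R/4$, and {\it shallow} if it is deep in no gap. The centers of the shallow cubes are covered by the shells of Lemma \ref{gaps} and two further shells for each gap. Hence there are at most $CN/s$ shallow cubes.

Since $\ell_Q\le d(x_Q)/4$, a deep cube satisfies $2Q\subseteq\{6r\le|x-a|\le R/3\}$. If $x\in2Q\cap2Q'$, then $|x-x_{Q'}|\le\ell_{Q'}\le|x-a|/2$ by \eqref{whitney}, and so $Q'$ is centered in the same gap. Thus a neighbor of a deep cube is either deep in the same gap, or one of the at most $C$ shallow cubes centered in that gap.

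There is one block for each shallow cube, with $\vartheta_i:=\theta_Q$ and $V_i:=2Q$. There is one block for each gap that has deep cubes; here $\vartheta_i$ is the sum of their $\theta_Q$ and $V_i$ is the union of their $2Q$. If $r=0$, we add $a$ to $V_i$ and set $\vartheta_i(a):=1$, so that $\vartheta_i=1$ near $a$. Statement (ii) follows from Lemma \ref{gaps}. We put $E_i:=E\cap V_i$, and compute these sets by one query for each point of $E$.

For a shallow cube, $B(x_Q,2\ell_Q)$ misses $X$, and so (G4) gives $\#E_i\le Cs$. For a gap, let $U_1$ and $U_2$ be the unions of intervals given by (G4) for $B(a,R/3)$ and $B(a,r)$, with $U_1:=E$ if $R=\infty$ and $U_2:=\{a\}$ if $r=0$. Then $U_1\setminus U_2$ is a union of at most $C$ intervals. It contains $E_i\setminus\{a\}$ and lies in $\{r<|x-a|\le2R/3\}$, which misses $X$. Again $\#E_i\le Cs$.

For a shallow cube $Q$, let $\Gamma_Q$ be the set of points in $3Q$ of a cubic lattice of mesh $\ep\ell_Q$. We translate all these sets by one nonzero vector that is shorter than the least distance between distinct points of $E\cup\bigcup_Q\Gamma_Q$, which is found by (G1). They then miss $E$. Let $\Gamma_i$ be the union of $\Gamma_Q$ over the shallow cubes for which $2Q$ meets $V_i$. There are at most $C$ such cubes. This proves (i) and the cost bounds.

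To prove (iii), let $\max_i\|f_i\|_{\cB}=1$. Near a point that lies in $2Q$ for no shallow cube $Q$, a single $\vartheta_i$ equals $1$, and there is nothing to prove. Let $x\in2Q$ with $Q$ shallow, and let $x\in V_i\cap V_{i'}$. The difference $h:=f_i-f_{i'}$ vanishes on $\Gamma_Q$, which contains a tensor grid of $(m+1)^n$ adjacent lattice points within distance $C\ep\ell_Q$ of $x$. On this grid $|J_xh|\le C(\ep\ell_Q)^m$ by Taylor's theorem. Lagrange interpolation then yields $|\partial^\beta h(x)|\le C(\ep\ell_Q)^{m-|\beta|}$. As also $|\partial^\beta h(x)|\le C$, we have $|\partial^\beta h(x)|\le C(\ep\ell_Q)^{|\gamma|}$ whenever $|\beta+\gamma|\le m$. Since $|\partial^\gamma\vartheta_i(x)|\le C\ell_Q^{-|\gamma|}$, statement (iii) follows from \eqref{patch}.
\end{proof}

We are now in a position to prove the main result.

\begin{thm}\label{main}
Suppose that $\cB=C^m(\R^n)$ is equipped with a norm satisfying \eqref{norms}. There exist a constant $C$, depending only on $m$, $n$ and $C_0$, and a deterministic algorithm with the following property. Given any $N$ distinct points $x_j\in\R^n$, tolerances $\sigma_j\ge0$, data $\by\in\R^N$ and $0<\ep\le1/2$, it computes an $\ep$-solution $(\hat f,\bc)$ of problem \eqref{mni} with at most
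$$
CN\log N+\ep^{-C}N
$$
operations and $\ep^{-C}N$ storage. Afterwards, $D\hat f(x)$ is obtained for any $x\in\R^n$ with at most $C\log(N/\ep)$ operations.
\end{thm}
\begin{proof}
It suffices to compute a $C\ep$-solution for small $\ep$. Let $s:=\lceil(\ep^{-1}\log N)^{C_*}\rceil$, where the constant $C_*\ge1$ is chosen below. Note that
\begin{equation}\label{young}
(\ep^{-1}\log s)^C\le(\ep^{-1}\log\log N)^{C'}\le\ep^{-2C'}+(\log\log N)^{2C'}\le\ep^{-2C'}+C''\log N
\end{equation}
for suitable constants $C'$ and $C''$. If $s>N$, we apply Theorem \ref{basic}. By \eqref{young} its cost is as claimed. This cost, and hence the storage, is also at most $(\ep^{-1}\log N)^C\le\ep^{-C}N$.

Let $s\le N$ and apply Lemma \ref{blocks}. For $(f,\by)\in\cX$, consider problem \eqref{mni} on the set $E_i\cup\Gamma_i$, with the data $y_j$ and tolerances $\sigma_j$ on $E_i$, and with the data $f(x)$ and tolerance zero at $x\in\Gamma_i$. We define $\cN_i(f,\by)$ to be its infimum. This is a seminorm on $\cX$. Since $f$ itself competes in the local problem, $\cN_i\le\|\cdot\|$. Hence (L1) and (L2) hold with $H=\ep^{-C}$.

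Suppose that $f_i$ is the function in an $\ep$-solution of the $i$th local problem, and set $\hat f:=\sum_i\vartheta_if_i$. Each $f_i$ equals $f$ on $\Gamma_i$, so that Lemma \ref{blocks} (iii) applies. Moreover, $\hat f(x_j)-y_j$ is a convex combination of the numbers $f_i(x_j)-y_j$ with $x_j\in E_i$. Therefore
\begin{equation}\label{glue}
\|(\hat f,\by)\|\le(1+C\ep)\cN(f,\by),
\end{equation}
which gives (L3). By \eqref{sandwich}, the coefficient vector in an $\ep$-solution of the local problem defines a functional $\nu$ as required of a local solve. Thus a local solve is one application of Theorem \ref{basic} to at most $Cs+H$ points.

We apply Proposition \ref{solver} to obtain $f$ and $\bc$. We then solve each local problem once more with this $f$, and form $\hat f$. By \eqref{glue}, $(\hat f,\bc)$ is a $C\ep$-solution.

It remains to add up the costs. Since $L\le CN/s$, we may choose $C_*$ so large that $s\ge H$ and that the term $L(H\log(NL))^C$ in Proposition \ref{solver} is at most $CN$. The local solves cost in total at most
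$$
L(H\log\log(NL))^C\cdot(\ep^{-1}\log s)^Cs\le(\ep^{-1}\log s)^CN
$$
operations. Together with \eqref{young} and Lemma \ref{blocks}, this proves the bound on the number of operations.

The preparation of $\cT$ uses $CN$ storage, and so does the rest of the work in Proposition \ref{solver} outside the local solves. The retained functionals occupy $LH^Cs\le\ep^{-C}N$ cells. The local solves are done one at a time, each in at most $(\ep^{-1}\log N)^C\le\ep^{-C}N$ cells. The final functions $f_i$ occupy $\ep^{-C}s$ cells each. Finally, by Lemma \ref{blocks} (ii), a query for $\hat f$ costs $C\log N$ operations and at most $C$ queries for the functions $f_i$.
\end{proof}

For exact interpolation, the theorem also determines the infimum and solves the problem for the coefficients that was considered in \cite[Section 4]{WX}.

\begin{cor}\label{infimum}
Let $\by\ne0$, $0<\ep\le1/2$ and $m_0:=\inf\{\|f\|_{\cB}:\cL f=\by\}$. With $CN\log N+\ep^{-C}N$ operations one can compute a function $\hat f$ with $\cL\hat f=\by$ and $\|\hat f\|_{\cB}\le(1+\ep)m_0$, a number between $m_0/(1+\ep)$ and $m_0$, and a feasible vector of the problem
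$$
\inf\{\|\cL^*\bc\|_{\cB^*}:\langle\bc,\by\rangle=1,\ \bc\in\R^N\}
$$
whose value is at most $1+\ep$ times the infimum.
\end{cor}
\begin{proof}
We apply Theorem \ref{main} with all $\sigma_j=0$. By \eqref{sandwich}, $\hat f$ and $\langle\bc,\by\rangle$ have the first two properties. The vector $\bc/\langle\bc,\by\rangle$ has value at most $(1+\ep)/m_0$, while every feasible vector $\bc'$ satisfies $1=\langle\bc',\by\rangle\le m_0\|\cL^*\bc'\|_{\cB^*}$.
\end{proof}

\section{Regularization Problems}

We consider in this section noisy data with a weighted uniform loss. For $\sigma_j>0$, $\lambda>0$ and $p\ge1$, the regularization problem is to minimize
$$
\mathcal{R}(f):=e(f)^p+\lambda\|f\|_{\cB}^p,\quad\mbox{where}\quad e(f):=\max_{j\in\bN_N}\frac{|f(x_j)-y_j|}{\sigma_j},
$$
over $f\in\cB$. It reduces to a number of instances of \eqref{mni} that depends only on $\ep$.

\begin{thm}\label{regularization}
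For $0<\ep\le1/2$, a function $\hat f\in\cB$ with $\mathcal{R}(\hat f)\le(1+\ep)^p\inf_{f\in\cB}\mathcal{R}(f)$ can be computed with $\ep^{-C}N\log N$ operations. The storage and the cost of a query are as in Theorem \ref{main}.
\end{thm}
\begin{proof}
We may assume that $\by\ne0$ and, after multiplying all $\sigma_j$ by $\lambda^{1/p}$, that $\lambda=1$. For all integers $1\le k,l\le\lceil1/\ep\rceil$, we compute an $\ep$-solution $(f_{kl},\bc_{kl})$ of \eqref{mni} with the tolerances $k\sigma_j/l$. By \eqref{epsol},
$$
\mathcal{R}(f_{kl})^{1/p}\le b_{kl}:=(1+\ep)\langle\bc_{kl},\by\rangle\big(1+(k/l)^p\big)^{1/p}.
$$
We let $\hat f$ be the function $f_{kl}$ with the smallest $b_{kl}$.

Let $f\in\cB$ and $v:=\mathcal{R}(f)^{1/p}$. We choose the least $k,l\ge1$ with $e(f)\le k\ep v$ and $\|f\|_{\cB}\le l\ep v$. For the corresponding tolerances $\|(f,\by)\|\le l\ep v$, and hence $\langle\bc_{kl},\by\rangle\le l\ep v$. By the Minkowski inequality,
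$$
b_{kl}\le(1+\ep)\big((k\ep v)^p+(l\ep v)^p\big)^{1/p}\le(1+\ep)(1+2\ep)v .
$$
Replacing $\ep$ by $\ep/4$ completes the proof.
\end{proof}

For an arbitrary loss function and an increasing regularizer, Theorem \ref{representer} still reduces the regularization problem to one in $\ep^{-C}N$ variables, at the price of a factor $1+C\ep$ in the norm and with no change in the loss. We have not proved a nearly linear cost for such losses, in particular for the least squares loss. Our argument uses the linear operator of Theorem \ref{FK}, which is specific to uniform tolerances.

\section{Conclusions}

We have shown that minimum norm interpolation in $C^m(\R^n)$ can be solved to any fixed relative accuracy at the same order of cost as was known for solving it up to a large constant. The contributions of the paper are the following.
\begin{itemize}
\item For all $m$ and $n$ and arbitrary data, an interpolant whose norm is within a factor $1+\ep$ of the infimum is computed with $CN\log N+\ep^{-C}N$ operations.
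\item The coefficients in the representer theorem and the infimum are obtained to the same accuracy at the same cost, and no step of the computation is infinite dimensional.
\item The interpolants admit a sparse parametrization whose distortion is logarithmic in the number of points and independent of their positions.
\item Data with tolerances are covered by the same bound, and regularization with a weighted uniform loss is solved with $\ep^{-C}N\log N$ operations.
\end{itemize}

These results concern exact real arithmetic. We have not tried to make the exponent of $1/\ep$ small, and the constants of \cite{FK1,FK2} enter the running time, although they no longer affect the quality of the solution. Practical versions of the method and other loss functions remain to be studied.

\end{document}
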